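\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\func}[1]{\textnormal{\scshape #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\title{Lower Bounds for Fast Updates in the Cell-Probe Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that maintaining partial sums in an array of $n$ bits, with
polylogarithmic query time and cells of $\Theta(\lg n)$ bits, requires
amortized update time $\Omega(\sqrt{\lg n}/\lg\lg n)$. To our knowledge,
no superconstant bound was known. It follows that the exponent $1/2$ in
the update time of Chan and \Pat{} is optimal. More generally, \Pat{} and
Demaine determined the cost of fast updates when an update fills a
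constant fraction of a word, and left smaller updates open. We show that
their trade-off then acquires a second term. The two terms determine the
optimal update time to within a factor $O(\sqrt{\lg\lg n})$ for every word
size, every update size, and every query time between $\lg^2 n$ and $n$.
In external memory we obtain a tight bound: buffer trees of large degree
are optimal for counting, with no comparison or indivisibility assumption.
The new lower bounds allow each query to err with constant probability.
\end{abstract}

\section{Introduction}

In the cell-probe model, a data structure pays only for its accesses to a
memory of $b$-bit cells. Lower bounds in this model therefore apply to
every way of packing, hashing or encoding data in words. Packing matters
most when updates are small. Many updates then fit in one cell, and a
single probe can move all of them through the data structure.

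Consider the partial-sums problem with $\delta$-bit updates, update time
$t_u$ and query time $t_q$. For $\delta=\Omega(b)$, \Pat{} and Demaine
\cite{PD06} proved the optimal trade-offs $t_q\lg(t_u/t_q)=\Omega(\lg n)$
and $t_u\lg(t_q/t_u)=\Omega(\lg n)$. They also found the optimal form of
the first trade-off for all $\delta$. For the second, which governs fast
updates, their argument gives
\begin{equation}\label{eq:pd}
 t_u\lg(t_q/t_u)=\Omega\Bigl(\frac{\delta}{b}\lg n\Bigr).
\end{equation}
For an array of bits and $b=\Theta(\lg n)$, the right side is a constant.
They listed this regime as an open problem, and suggested that a solution
would have to account for the indices of the updates as well as their
values \cite[\S10]{PD06}.

This paper gives such an argument. For an array of bits and
$b=\Theta(\lg n)$, we prove
\[
 t_u=\Omega\Bigl(\sqrt{L/\lg L}\Bigr),\qquad
 \text{where } L=\frac{\lg n}{\lg t_q}\text{ and } t_q\ge\lg^2 n.
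\]
Update time $O(\sqrt L)$ is achievable. Thus the logarithmic trade-off for
large updates becomes a square-root trade-off for small ones, and constant
update time forces query time $n^{\Omega(1)}$.

The square root has a simple explanation. Cut the index of an update into
$J$ pieces. A data structure can spend one probe per piece to put that
piece where it will be needed. The piece then travels through about $L/J$
buffers, occupying a $1/J$ fraction of a cell in each. The total cost is
about $J+L/J$. One might hope to do better, since each buffer uses only a
few bits of a piece. We construct a sequence of operations in which each
piece may be asked for one of its digits, but neither the digit nor the
time of the request can be foreseen cheaply. The data structure must then
either carry whole pieces or spend nearly a probe on each request.

Section~\ref{sec:results} states the results, Section~\ref{sec:history}
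discusses earlier work, and Section~\ref{sec:models} fixes the model.
Section~\ref{sec:lower} reduces the lower bounds to a two-player game,
which is analyzed in Section~\ref{sec:game}. Section~\ref{sec:upper} gives
the upper bounds, Section~\ref{sec:select} treats \func{select}, and
Section~\ref{sec:open} lists open problems.

\section{Results}\label{sec:results}

We write $\lg x$ for $\log_2\max\{2,x\}$ and $[N]$ for $\{1,\dots,N\}$.
Throughout, $n$ is sufficiently large and $b\ge\lg n$.

\subsection{The Partial-Sums Problem}

The data structure represents an array $A[1..n]$, initially zero, and
supports two operations.
\begin{description}
\item[\quad$\func{update}(i,\Delta)$:] set $A[i]$ to the $\delta$-bit
 integer $\Delta$.
\item[\quad$\func{sum}(i)$:] return $A[1]+\dots+A[i]$.
\end{description}
Sums are assumed to fit in a cell. We allow queries to be slower than
updates by a factor $\rho$, and use the notation
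\[
 \lg^2 n\le\rho\le n,\qquad L=\frac{\lg n}{\lg\rho}.
\]

\begin{theorem}\label{thm:main}
For every $\delta\ge1$, a cell-probe data structure for partial sums with
$t_q\le\rho\,t_u$ must have
\[
 t_u=\Omega\left(\sqrt{\frac{\lg n}{b}\cdot\frac{L}{\lg L}}\right).
\]
This holds under amortization and Monte Carlo randomization with error
$1/3$. It holds even if every update changes a $0$ to a $1$ and queries
return only the parity of the sum.
\end{theorem}

For $b=\Theta(\lg n)$ and any $t_q\le\lg^{O(1)}n$, the theorem gives
$t_u=\Omega(\sqrt{\lg n}/\lg\lg n)$, whereas \eqref{eq:pd} gives nothing
for $\delta=1$. In general, the new bound exceeds \eqref{eq:pd} when
$\delta=o(\sqrt{b\lg\rho/\lg L})$. It applies directly to rank queries in
an insertion-only set of integers, and by a reduction to \func{select}.

To show that the bound is nearly tight, we work out the construction of
Chan and \Pat{} \cite{CP10} for general parameters.

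\begin{theorem}\label{thm:upper}
There is a deterministic cell-probe data structure for partial sums with
$t_q\le\rho$ and amortized update time
$O\bigl(1+\delta L/b+\sqrt{L\lg n/b}\bigr)$.
\end{theorem}

The bound \eqref{eq:pd} holds for amortized Las Vegas data structures with
$t_u\le t_q$ \cite[\S5.5]{PD06}. Combining it with the two theorems gives
the following trade-off.

\begin{corollary}\label{cor:all}
Let $t_u^*$ be the least amortized update time of a Las Vegas data
structure with query time at most $\rho$. For all $b$ and $\delta$,
\[
 \Omega\left(1+\frac{\delta}{b}L+\sqrt{\frac{L\lg n}{b\lg L}}\right)
 \ \le\ t_u^*\ \le\
 O\left(1+\frac{\delta}{b}L+\sqrt{\frac{L\lg n}{b}}\right).
\]
\end{corollary}

The two sides differ by a factor $O(\sqrt{\lg L})$, which we do not
eliminate. They agree when $\delta\ge\sqrt{b\lg\rho}$.

\subsection{External Memory}

Here a cell is a page of $B$ words, so $b=B\lg n$. The data structure also
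has a cache, which allows $t_u$ to be far below $1$.

\begin{theorem}\label{thm:ext}
For every constant $\eps\in(0,1)$ there is a constant $c_\eps>0$ with the
following property. Suppose the cache holds between $b$ and $n^{1-\eps}$
bits, $\rho\le n^{c_\eps}$, and $t_q\le\rho\,t_u$. Then, for the problem and
error allowed in Theorem~\ref{thm:main},
\[
 t_u=\Omega\left(\min\left\{\frac LB,\ \sqrt{\frac{L}{B\lg L}}\right\}\right).
\]
In particular, $t_u=\Omega(\frac1B\log_\rho n)$ whenever $B\ge\lg n$.
\end{theorem}

For an array of bits, the last bound improves \eqref{eq:pd} by a factor
$\lg n$. When $\rho\ge B^2$, buffer trees match it for additive updates
(Section~\ref{sec:upper}).

\section{Previous Work}\label{sec:history}

\subsection{Cell-Probe Lower Bounds}

Fredman and Saks \cite{FS89} proved $t_q\lg(bt_u)=\Omega(\lg n)$ for
partial sums modulo~$2$. Their method was refined in \cite{AHR98,PT07}.
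None of these trade-offs constrains $t_u$ once $t_q$ exceeds a suitable
multiple of $\lg n$. The information-transfer method of \cite{PD06} does
constrain $t_u$, through \eqref{eq:pd}, and we know of no later improvement
to \eqref{eq:pd} for small $\delta$ and slow queries.

For fully dynamic connectivity, \Pat{} and Thorup \cite{PT11} strengthened
the fast-update trade-off of \cite{PD06}, showing that $t_u=o(\lg n)$
forces $t_q\ge n^{1-o(1)}$. Yu \cite{Yu16} proved a bound for interval
union that also uses very few queries. Alman, Wang and Yu \cite{AWY18}
extended logarithmic bounds to data structures that err often. Bounds of
$\Omega((\lg n/\lg\lg n)^2)$ are known for harder problems \cite{Lar12},
and recently for Boolean ones \cite{Ko26a,Ko26b}. These results do not
bound the update time for sums of bits.

\subsection{Upper Bounds for the Partial-Sums Problem}

Dietz \cite{Die89} supported small updates and queries in
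$O(\lg n/\lg\lg n)$ time each. Chan and \Pat{} \cite{CP10} kept this query
time and lowered the update time for bits to $O(\lg^{1/2+\eps}n)$, by
cutting a trie into layers and buffering within each layer.
Theorem~\ref{thm:main} shows that the exponent $1/2$ cannot be lowered,
even with query time $2^{(\lg n)^{o(1)}}$.

\subsection{Buffering in External Memory}

Buffer trees are due to Arge \cite{Arg03}. Lower bounds on buffering are
known in the comparison model \cite{BF03}, the indexability model
\cite{Yi12}, and a model of merged sorted runs \cite{WLC26}. The cell-probe
bounds for membership in \cite{VZ10,IP12} concern query times of at most
$O(\lg n)$.

The restrictions in those models can matter. With a cache of
$n^{\Omega(1)}$ bits and $B\ge\lg n$, Iacono and \Pat{} \cite{IP12} beat
buffer trees for dictionaries, achieving $t_u=O(\frac1B\lg\lg n)$ with
sublogarithmic queries. They raised the possibility of similar gains for
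ordered problems. Theorem~\ref{thm:ext} excludes such a gain for counting.
If $B\ge\lg n$ and both $B$ and $t_q$ are polylogarithmic, then
$t_u=\Omega(\frac1B\lg n/\lg\lg n)$.

\subsection{Techniques That We Use}

We charge probes to time scales as in \cite{PD06}. Our game contains many
copies of augmented indexing \cite{MNSW98}. Counting the cells read by a
batch of operations as an unordered subset is an idea of \Pat{} and Thorup
\cite{PT06}. Lemma~\ref{lem:partition} is the density-restoring partition
of G\"o\"os, Pitassi and Watson \cite{GPW17}; see also
\cite{GLMWZ16,CDGS18}. Guessing a short advice string and then applying an
exponentially small bound on success is a standard use of direct product
theorems, as in \cite{KSW07}. Our contribution is the hard sequence, the
game, and its analysis.

\section{Models}\label{sec:models}

Memory cells have $b$-bit addresses and $b$-bit contents. A probe reads a
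cell and may rewrite it, and queries may write. Computation is free. In the
ordinary model, only the memory persists between operations, and each
operation is charged at least one probe. In the external-memory model the
cache also persists, and there is no minimum charge.

The data structure may read a random string for free, and its initial state
may depend arbitrarily on that string. It has times $t_u,t_q$ if every fixed
sequence of $M$ updates and $M'$ queries costs at most $Mt_u+M't_q$ probes
in expectation. It has error $1/3$ if each query of each fixed sequence is
answered correctly with probability at least $2/3$.

Our strings are over an alphabet $\Sigma$ of $a=2^{13}$ digits. By taking
the majority of a constant number of independent copies, we assume that the
error is at most $1/(240a)$. This changes the times, the cell size and the
cache size by constant factors.

We use two standard estimates. For reals $0<r\le T$, a set of size at most
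$T$ has at most $(\mathrm eT/r)^r$ subsets of size at most $r$. A sum of
independent indicators with mean at most $\nu$ reaches $y\ge\nu$ with
probability at most $(\mathrm e\nu/y)^y$.

\section{Lower Bounds for Fast Updates}\label{sec:lower}

\subsection{The Hard Sequence}

Fix $\eps\in(0,1)$ and integers $J\ge1$ and $k\ge2$. Set
\[
 \lambda=\lceil3\log_a\rho\rceil,\quad Q=a^\lambda\ge\rho^3,\quad
 K=3\lambda k,\quad D=2KJ,\quad R=\lceil n^{1-\eps}\rceil.
\]
We require $D\le\frac\eps3\log_a n$, so that $Ra^{2D}\le n$.

\paragraph{Updates.}
The sequence consists of $a^D$ \emph{rounds}. Each round contains one update
in each of $R$ \emph{lanes}, possibly followed by queries. There are
$M=Ra^D$ updates in all. Every update has a \emph{key} in $\Sigma^D$, and
writes a $1$ at the array position (lane, key, round), where triples are
ordered lexicographically. No position is written twice. The positions with
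a given lane and a given key prefix form an interval, so two queries give
the parity of the number of updates with that lane and prefix.

\paragraph{Levels and templates.}
Divide the $D$ key positions into $J$ \emph{zones} of length $2K$. The zone
occupying positions $p+1,\dots,p+2K$ has $k$ \emph{levels}, namely the
numbers $p+3\lambda,p+6\lambda,\dots,p+K$.

At level $s$, divide the rounds into consecutive \emph{short blocks} of
$a^{s-2\lambda}$ rounds, and also into consecutive \emph{long blocks} of
$a^{s+\lambda}$ rounds. A long block consists of $Q^3$ short blocks, and
lies inside one short block of every higher level. For each level $s$, each
long block of that level, each lane, and each prefix in $\Sigma^s$, draw an
independent uniform \emph{template} in $\Sigma^K$.

\paragraph{Keys.}
Each update independently draws a uniform string $\xi\in\Sigma^D$ and one
independent \emph{label} per zone. A label is blank with probability $1/2$.
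Otherwise it is a uniform pair $(s,e)$, where $s$ is a level of the zone and
$e\in[K]$.

The key is formed from left to right. It equals $\xi$, with one exception
for each label $(s,e)$: positions $s+1,\dots,s+e-1$ receive the first $e-1$
digits of a template. This is the level-$s$ template belonging to the
update's long block, its lane, and the first $s$ digits of its key.

\paragraph{Queries.}
At the end of each long block of level $s$, take each of its templates,
with its lane and its prefix $g\in\Sigma^s$. For all $e\in[K]$ and
$d\in\Sigma$, ask for the parity of the number of keys so far in that lane
that begin with
\[
 g,\quad\text{the first $e-1$ digits of the template},\quad d.
\]
Each level contributes $2aK/Q$ queries per update. Since $K$ and $Jk$ are at
most $\lg n$, the total number of queries is at most $M/\rho$.

The templates make many updates cluster around the same few queries. This
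lets the queries depend on a fresh digit of every update with a label at
level $s$. Yet each key, seen alone, is uniform and independent of its
labels.

\subsection{Obtaining the Trade-Offs}

\begin{lemma}\label{lem:main}
Suppose a data structure has error at most $1/(240a)$ and keeps no state
outside memory between rounds. On the hard sequence, its expected number of
probes exceeds $Mt$, where
\[
 t=10^{-6}\min\left\{\frac{J}{\lg(Jk)},\ \frac{JkK}{b}\right\}.
\]
\end{lemma}

The first term corresponds to serving each label separately. The second
corresponds to carrying $K$ digits through each of the $Jk$ levels. We first
deduce the theorems from the lemma.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ext}]
Let $L_0=\lfloor\frac{\eps\log_a n}{18\lambda}\rfloor$. For
$\rho\le n^{c_\eps}$ with $c_\eps$ small enough, we have $L_0\ge2$,
$L_0=\Theta(L)$ and $\lambda L_0=\Theta(\lg n)$. Put
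\[
 \kappa=\sqrt{\frac{b}{\lambda\lg L_0}}\ge1,\qquad
 k=\min\{L_0,\lceil2\kappa\rceil\},\qquad J=\lfloor L_0/k\rfloor.
\]
Then $L_0/2\le Jk\le L_0$, so the requirement on $D$ holds. Moreover,
\[
 \frac{J}{\lg(Jk)}\ge\frac{L_0}{6\kappa\lg L_0},\qquad
 \frac{JkK}{b}\ge\frac{\lambda L_0}{b}\min\{L_0,\kappa\}.
\]
Hence
\begin{equation}\label{eq:t}
 t=\Omega\left(\min\left\{\frac{L\lg n}{b},\
   \sqrt{\frac{L\lg n}{b\lg L}}\right\}\right).
\end{equation}
If $t_q\le\rho t_u$, the hard sequence costs $O(Mt_u)$ probes in
expectation.

In external memory, save the cache in reserved cells at the end of every
round and reload it at the start of the next. This costs $O(R/b)$ probes per
round. Lemma~\ref{lem:main} then gives $t_u+1/b=\Omega(t)$. By
\eqref{eq:t}, $bt=\Omega(\lg n)$, so the term $1/b$ is negligible. This
proves Theorem~\ref{thm:ext}; its last assertion uses $L\lg L\le\lg n$.

In the ordinary model, take $\eps=1/2$. If $\rho>n^{c_\eps}$ or $L\lg n<b$,
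the bound of Theorem~\ref{thm:main} is $O(1)$ and follows from $t_u\ge1$.
Otherwise the second term in \eqref{eq:t} is the smaller one, and
$t_u=\Omega(t)$ is the desired bound.
\end{proof}

\subsection{A Game for One Short Block}

In the following game, Alice stands for a short block and Bob for the rest
of its long block. The parameters are $N,K,Q,b$, a real $r>0$, and a
probability $\varphi>0$. Write $m=\varphi N$.

A table $Y$ has independent uniform entries $Y_{i,j}\in\Sigma^K$, for
$i\in[N]$ and $j\in[Q]$. Each \emph{item} $i\in[N]$ independently draws the
following.
\begin{itemize}
\item A uniform index $\sigma_i\in[Q]$.
\item An independent value $E_i$, which is $\bot$ with probability
 $1-\varphi$ and otherwise uniform in $[K]$. If $E_i\ne\bot$, the item is
 \emph{marked}, and position $(i,E_i)$ is a \emph{target}.
\item A string $x_i\in\Sigma^K$. For a marked item, the first $E_i-1$ digits
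 are \emph{copied} from $Y_{i,\sigma_i}$. All other digits are independent
 and uniform.
\end{itemize}
The players are deterministic and act in four steps.
\begin{enumerate}
\item Bob sees $Y$ and builds a dictionary $W(Y)$ of at most $mQ^4$ cells.
 A cell is an address with its contents, each of $b$ bits.
\item Alice sees $(\sigma,x)$ and adaptively looks up at most $r$ addresses.
 If an address is absent from $W(Y)$, the run \emph{fails} and the players
 lose.
\item Alice sends Bob a set of at most $r$ cells of her own making.
\item Bob sees $Y$, $\sigma$, $E$ and the message. He guesses the digit
 $x_{i,E_i}$ of every marked item.
\end{enumerate}
The players win if at least $m/2$ guesses are correct.

\begin{lemma}\label{lem:game}
Let $\eta=1/2400$. Suppose $\varphi\le1/3$, $Q\ge2^{28}(K/\varphi)^2$,
$r\le\eta m$ and $rb\le\eta NK$. Then the players win with probability at
most $6\cdot2^{-m/400}$.
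\end{lemma}

We prove this in Section~\ref{sec:game}, after showing that it implies
Lemma~\ref{lem:main}.

\subsection{Proof of Lemma \ref{lem:main}}

Suppose the expected number of probes is at most $Mt$.

\paragraph{Choosing a block.}
The \emph{predecessor} of a probe is the previous probe to the same cell, if
there is one. A probe \emph{crosses} at level $s$ if it and its predecessor
lie in the same long block but in different short blocks of that level.
Because the blocks are nested, a probe crosses at no more than one level.
Fix a level $s$ with at most $Mt/(Jk)$ crossing probes in expectation.

Let $u$ be a uniformly random short block of this level, and let $z$ be its
long block. The block $u$ has $U=Ra^{s-2\lambda}$ updates. Call a probe in
$u$ \emph{incoming} if it crosses at level $s$, and \emph{outgoing} if it is
the predecessor of such a probe. The expected number of incoming and
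outgoing probes together is at most $2Ut/(Jk)$. Set
\[
 N=\frac U4,\qquad\varphi=\frac1{k+1},\qquad m=\varphi N\ge\frac U{6k},
 \qquad T=10Ut,\qquad r=\frac{20Ut}{Jk}.
\]
Note that $m\to\infty$, since $U\ge R$.

\paragraph{Choosing the items.}
Call an update of $u$ a \emph{candidate} if its label in the zone of $s$ is
blank or has level $s$. Its \emph{stem} consists of its lane and the first
$s-\lambda$ digits of its key. We claim that, with probability $1-o(1)$, at
least $N$ candidates have a stem shared by no other candidate.

Condition on all labels, and let the zone of $s$ begin at position $p+1$.
Consider two candidates in the same lane. Let $s'$ be the lowest level below
$p$ at which they share a long block, or $s'=p$ if there is none. The first
$s'$ digits of their keys are uniform and come from disjoint sources, so
they agree with probability $a^{-s'}$. Positions $p+1,\dots,s-\lambda$ come
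from the two strings $\xi$, and there are at least $2\lambda$ of these
positions. A lane has $a^{s-2\lambda}$ updates in $u$, and $a^{s'+\lambda}$
updates in a long block of level $s'$. So the expected number of other
candidates sharing a given candidate's stem is at most
\[
 \Bigl(a^{s-2\lambda}a^{-p}+\sum_{\text{levels }s'<p}a^{s'+\lambda}a^{-s'}
 \Bigr)a^{-(s-\lambda-p)}\le\frac{1+Jk}{Q}=o(1).
\]
By Markov's inequality, with probability $1-o(1)$ at most $U/12$ candidates
share a stem. Updates are candidates independently with probability at least
$1/2$, so with probability $1-o(1)$ there are at least $U/3$ candidates. The
claim follows. When there are enough, \emph{select} the first $N$ candidates
with unshared stems.

\paragraph{Fixing the remaining randomness.}
First reveal $u$, the coins of the data structure, all random choices of
updates outside $u$, and all templates except the level-$s$ templates of
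$z$. For each update in $u$, reveal whether it is a candidate, its labels in
the other zones, and its string $\xi$ outside positions
$s-\lambda+1,\dots,s+K$. This determines the stems and the selection. Next
reveal all remaining choices of unselected updates, and all remaining
templates whose lane and prefix do not extend a selected stem.

What remains is exactly an input to the game. For the $i$th selected update:
\begin{itemize}
\item $Y_{i,1},\dots,Y_{i,Q}$ are the $Q$ templates under its stem;
\item $\sigma_i$ is given by key positions $s-\lambda+1,\dots,s$;
\item $E_i=e$ if its label is $(s,e)$, and $E_i=\bot$ if the label is blank;
\item $x_i$ is given by key positions $s+1,\dots,s+K$.
\end{itemize}
The item is marked with probability
$\frac{1/(2k)}{1/2+1/(2k)}=\varphi$.

Given the revealed information, all operations before $z$ are fixed. The
operations in $z$ outside $u$ are functions of $Y$. The unselected updates in
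$u$ are fixed, since none uses a template in $Y$. The key of the $i$th
selected update is a function of $(\sigma_i,x_i)$. Finally, unless $u$ is the
last short block of $z$, the queries in $u$ are fixed.

\paragraph{Good executions.}
An update of $u$ with label $(s,e)$ is \emph{spoiled} if, at the end of $z$,
one of the $2a$ queries for its template and this $e$ is answered wrongly.
The error guarantee holds for each fixed sequence, so the expected number of
spoiled updates is at most $\frac U{2k}\cdot\frac{2a}{240a}\le m/40$. Call an
execution \emph{good} if:
\begin{enumerate}
\item $u$ is not last in $z$, there are $N$ selected updates, and at least
 $3m/4$ of them are marked;
\item at most $m/4$ updates are spoiled;
\item $u$ makes at most $T$ probes;
\item $z$ makes at most $Q^3T$ probes;
\item $u$ has at most $r$ incoming and outgoing probes together.
\end{enumerate}
The first condition fails with probability $o(1)$. By Markov's inequality,
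each of the others fails with probability at most $1/10$. We can therefore
fix the revealed information so that the execution is good with conditional
probability at least $1/2$.

\paragraph{Playing the game.}
An \emph{advice string} consists of two subsets of
$\{1,\dots,\lfloor T\rfloor\}$, each of size at most $r$. They are meant to
list the incoming and outgoing probes of $u$, numbered in time order. Each
advice string defines a strategy as follows.

Bob simulates $z$ up to the start of $u$. His dictionary holds the cells
probed in that period, with their current contents. If there are more than
$Q^3T$ of them, he uses an empty dictionary.

Alice simulates $u$ for at most $T$ probes. For a probe listed as incoming,
she uses the dictionary. For any other probe, she uses her own copy of the
cell if she has one, and otherwise the fixed memory from the start of $z$.
She sends the addresses and final contents of the cells touched by the probes
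listed as outgoing.

Bob writes these cells into his copy of memory and simulates the operations
after $u$, to the end of $z$. For a marked item $i$, let $\pi$ consist of its
stem, $\sigma_i$, and the first $E_i-1$ digits of $Y_{i,\sigma_i}$. For each
$d\in\Sigma$, the queries give him the parity of the number of updates that
begin with $\pi d$. He knows every unselected update and subtracts its
contribution. No other selected update has the same stem. So, if the answers
are correct, exactly one parity remains odd, namely the one for
$d=x_{i,E_i}$. He guesses this digit. Whenever a simulation does not finish
or this rule gives no answer, the players act arbitrarily within the rules.

In a good execution with the correct advice, both simulations are exact.
Indeed, a probe of $u$ that is not incoming has its predecessor in $u$, has
it before $z$, or has none. Likewise, any probe later in $z$ with a
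predecessor in $u$ finds its cell in Alice's message. Bob thus makes at least
$3m/4-m/4=m/2$ correct guesses.

\paragraph{Analysis.}
The definition of $t$ gives
\[
 r\le\frac{120\cdot10^{-6}\,m}{\lg(Jk)}\le\eta m,\qquad
 rb\le80\cdot10^{-6}NK\le\eta NK.
\]
Since $K/\varphi\le\lg^2n\le\rho$ and $Q\ge\rho^3$, we have
$Q\ge2^{28}(K/\varphi)^2$. The dictionary has at most
$Q^3T=40(k+1)t\,mQ^3\le mQ^4$ cells. So Lemma~\ref{lem:game} applies to each
strategy. The number of advice strings is at most
\[
 (\mathrm eT/r)^{2r}=(\mathrm eJk/2)^{2r}\le2^{4r\lg(Jk)}\le2^{m/800}.
\]
Every good execution is won by one of these strategies. Therefore
$\frac12\le2^{m/800}\cdot6\cdot2^{-m/400}$, which is false for large $n$.
\qed

\section{Handling Adaptive Lookups}\label{sec:game}

We now prove Lemma~\ref{lem:game}, and assume its hypotheses throughout.
Alice's message can make only a small fraction of her digits predictable, and
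to win she needs many targets to be among them. She cannot recognize targets
from $(\sigma,x)$, which is independent of $E$. The difficulty is that her
lookups return far more than $m$ bits about $Y$. We show that this
information is useful for only a few of her items.

\subsection{Setup}

A \emph{view} is a set $\tau$ of at most $r$ cells with distinct addresses.
Say that $(\sigma,x)$ \emph{accepts} $\tau$ if Alice, run with $\tau$ as the
dictionary, does not fail and looks up every cell of $\tau$. For a view
$\tau$ and a message $\mu$, define
\[
 \mathcal B_\tau=\{Y:\tau\subseteq W(Y)\},\qquad
 \mathcal A_{\sigma,\tau,\mu}=
 \{x:(\sigma,x)\text{ accepts $\tau$ and then sends }\mu\}.
\]
A run avoids failure, retrieves exactly $\tau$, and sends $\mu$ if and only
if $Y\in\mathcal B_\tau$ and $x\in\mathcal A_{\sigma,\tau,\mu}$. In
particular, for fixed $(\sigma,x)$, the sets $\mathcal B_\tau$ of the accepted
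views are pairwise disjoint. There are at most $2^{3rb}\le2^{3\eta NK}$
views, and at most as many messages.

\subsection{Predictable Digits}

Order the positions $(i,e)$ lexicographically. The \emph{context} of $(i,e)$
consists of the digits of $x$ at all earlier positions, together with the
copied digits of all marked items $i'>i$.

Given a set $\mathcal A$, call a digit \emph{likely} at $(i,e)$ if it occurs
there in more than $1/16$ of the members of $\mathcal A$ that agree with the
context. At most $16$ digits are likely, and none is likely if no member
agrees. The position is \emph{predictable} if $x_{i,e}$ is likely. For fixed
$\mathcal A$ and $x$, the predictable positions of item $i$ depend on $E$
only through $E_{i+1},\dots,E_N$. In a run that does not fail, we use these
terms with $\mathcal A=\mathcal A_{\sigma,\tau,\mu}$ for the actual view and
message.

\begin{lemma}\label{lem:predict}
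Except with probability $2\cdot2^{-m/400}$, the run fails or both of the
following hold.
\begin{enumerate}
\item[(a)] Fewer than $m/4$ correct guesses are at unpredictable targets.
\item[(b)] Fewer than $NK/100$ positions of unmarked items are predictable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), condition on $Y,\sigma,E$ and on a run without failure that has view
$\tau$ and message $\mu$. Bob's guesses are now fixed, and $x$ is uniform
among the members of $\mathcal A_{\sigma,\tau,\mu}$ with the prescribed
copied digits. Reveal the other digits in order. On reaching a target, we
know exactly its context. So the conditional probability that the guess is
correct and the target is unpredictable is at most $1/16$. Let $Z$ count such
targets, with $Z=0$ if the run fails, and let $|E|$ be the number of marked
items. Then
\[
 \Ex[2^Z]\le\Ex[(17/16)^{|E|}]=(1+\varphi/16)^N\le\mathrm e^{m/16}.
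\]
Hence $\Pr[Z\ge m/4]\le2^{-m/8}$.

For (b), condition only on $Y,\sigma,E$, and fix any pair $\tau,\mu$. The
digits that are not copied are independent and uniform. Reveal them in order.
The context of each position in an unmarked item is known before its digit is
revealed. So the position is predictable for $\mathcal A_{\sigma,\tau,\mu}$
with conditional probability at most $16/a=1/512$. The number $Z'$ of such
positions satisfies $\Ex[2^{Z'}]\le\mathrm e^{NK/512}$, and so
$\Pr[Z'\ge NK/100]\le2^{-NK/200}$. A union bound over the at most
$2^{6\eta NK}$ pairs gives $2^{-NK/400}\le2^{-m/400}$.
\end{proof}

\subsection{What the Lookups Reveal}

In the next lemma, probabilities refer to a uniform table $Y$. The lemma is
from \cite{GPW17}; we include the short proof.

\begin{lemma}\label{lem:partition}
Every set of tables can be partitioned into a remainder of probability at
most $2^{-NK}$ and a collection of \emph{parts}. For each part $P$ there is a
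set $I(P)$ of at most $40NK$ entries on which all tables in $P$ agree.
Moreover, every event $C$ that depends on $j$ entries outside $I(P)$ satisfies
$\Pr[C\mid P]\le2^{j/40}\Pr[C]$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of tables not yet assigned. While
$\Pr[\mathcal B]>2^{-NK}$, choose an inclusion-maximal set $I$ of entries for
which some value $y$ satisfies
\[
 \Pr[Y_I=y\mid\mathcal B]\ge2^{|I|/40}\Pr[Y_I=y].
\]
The empty set qualifies, so $I$ exists. Remove the part
$P=\mathcal B\cap\{Y_I=y\}$ and put $I(P)=I$. The left side is at most
$\Pr[Y_I=y]/\Pr[\mathcal B]$, so $|I|\le40NK$. Suppose a nonempty set $I'$
disjoint from $I$ had a value $y'$ with
$\Pr[Y_{I'}=y'\mid P]>2^{|I'|/40}\Pr[Y_{I'}=y']$. Then $I\cup I'$ would
qualify, contrary to maximality. Summing over values gives the bound for
events.
\end{proof}

Fix such a partition of every $\mathcal B_\tau$. Given $\sigma$, a part $P$
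\emph{covers} item $i$ if $(i,\sigma_i)\in I(P)$.

\begin{lemma}\label{lem:cover}
Except with probability $2\cdot2^{-m/400}$, the following holds for every
view $\tau\subseteq W(Y)$. The table $Y$ lies in a part of $\mathcal B_\tau$,
and that part covers fewer than $m/100$ items.
\end{lemma}

\begin{proof}
The remainders have total probability at most $2^{(3\eta-1)NK}\le2^{-m/400}$.
Fix a table $Y$ outside all of them. The number of views contained in $W(Y)$
is at most $(\mathrm eQ^4/\eta)^{\eta m}\le Q^{5\eta m}$, and each determines
one part containing $Y$.

The vector $\sigma$ is still uniform. A fixed part therefore covers the items
independently, and in expectation it covers at most
$40NK/Q=40Km/(\varphi Q)$ of them. It covers at least $m/100$ with
probability at most
\[
 \left(\frac{4000\,\mathrm eK}{\varphi Q}\right)^{m/100}\le Q^{-m/200}.
\]
A union bound gives $Q^{(1/480-1/200)m}\le2^{-m/400}$.
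\end{proof}

\subsection{Proof of Lemma \ref{lem:game}}

We define a score that has a small expectation but is exponentially large in
almost every winning run.

\paragraph{The score.}
Fix $(\sigma,x)$, a view $\tau$ that it accepts, and a part $P$ of
$\mathcal B_\tau$. These determine the message $\mu$, the set
$\mathcal A_{\sigma,\tau,\mu}$, and the set $X$ of covered items. For any
vector $E$, let $h_i$ be the number of predictable positions of item $i$.
Define $f_P(E)=\prod_{i\notin X}f_i$, where
\[
 f_i=\begin{cases}
 2&\text{if $i$ is marked and its target is predictable,}\\
 1&\text{if $i$ is marked and its target is unpredictable,}\\
 1-\dfrac{\varphi h_i}{(1-\varphi)K}&\text{if $i$ is unmarked.}
 \end{cases}
\]
Each factor is at least $1/2$, because $\varphi\le1/3$.

Let $p(E)$ be the original product distribution of $E$. The factor $f_i$
depends only on $E_i,\dots,E_N$. With $E_{i+1},\dots,E_N$ fixed, its average
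over $E_i$ is
\[
 \varphi+\frac{\varphi h_i}K+(1-\varphi)-\frac{\varphi h_i}K=1.
\]
Averaging out the items outside $X$ in increasing order, we obtain
\begin{equation}\label{eq:fair}
 \Ex_{E\sim p}\bigl[f_P(E)\bigm|(E_i)_{i\in X}\bigr]=1.
\end{equation}

Let $G$ be the event that the run does not fail, that $|E|\le2m$, and that
for the actual view $\tau$, the table $Y$ lies in a part $P$ of
$\mathcal B_\tau$ covering fewer than $m/100$ items. The \emph{score} $S$ is
$f_P(E)$ on $G$, and $0$ elsewhere.

\paragraph{The expected score is small.}
Condition on $(\sigma,x)$. Since $x$ is uniform for every value of
$(\sigma,E)$, the vector $E$ still has distribution $p$. Given $E$ as well,
$Y$ is uniform subject to the event
\[
 C_E=\{\text{$Y_{i,\sigma_i}$ and $x_i$ agree in their first $E_i-1$ digits,
 for every marked $i$}\}.
\]
Consider a part $P$ with covered set $X$. Let $F$ be the vector obtained from
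$E$ by unmarking all items outside $X$. Then $C_E=C_F\cap C'$, where $C_F$
depends on entries in $I(P)$, and $C'$ depends on at most $|E|$ entries
outside $I(P)$. These two events are independent. The part $P$ is either
disjoint from $C_F$ or contained in it. In the second case,
\[
 \Pr[P\mid C_E]=\frac{\Pr[P]}{\Pr[C_F]}\cdot\frac{\Pr[C'\mid P]}{\Pr[C']}.
\]
In either case, for $|E|\le2m$, Lemma~\ref{lem:partition} gives
\begin{equation}\label{eq:ratio}
 \Pr[P\mid C_E]\le2^{m/20}\Pr[P\mid C_F].
\end{equation}

In the sums below, $P$ ranges over the parts of accepted views that cover
fewer than $m/100$ items. These parts are pairwise disjoint. Group the
vectors $E$ according to $F$. Under $p$, each group has probability at most
$(\varphi/K)^{|F|}$. By \eqref{eq:ratio} and \eqref{eq:fair},
\begin{align*}
 \Ex[S\mid\sigma,x]
 &=\sum_P\ \sum_{|E|\le2m}p(E)f_P(E)\Pr[P\mid C_E]\\
 &\le2^{m/20}\sum_{|F|<m/100}(\varphi/K)^{|F|}\sum_P\Pr[P\mid C_F]\\
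 &\le2^{m/20}\sum_{j<m/100}\binom Nj\varphi^j.
\end{align*}
The last sum is at most
$100^{m/100}\sum_j(m/100)^j/j!=(100\,\mathrm e)^{m/100}\le2^{0.09m}$. Thus
$\Ex[S]\le2^{0.14m}$.

\paragraph{Winning runs have a large score.}
Exclude the exceptional events of Lemmas \ref{lem:predict} and
\ref{lem:cover}. Exclude also the event $|E|>2m$, which has probability at
most $\mathrm e^{-m/3}$ by the Chernoff bound. Any remaining winning run lies
in $G$.

Such a run has more than $m/4$ predictable targets, and fewer than $m/100$ of
them belong to covered items. So the marked items contribute a factor of at
least $2^{0.24m}$ to the score. Since $1-y\ge2^{-2y}$ for $0\le y\le1/2$, an
unmarked item has $f_i\ge2^{-3\varphi h_i/K}$. By
Lemma~\ref{lem:predict}(b), the unmarked items together contribute at least
$2^{-0.03m}$. Hence $S\ge2^{0.21m}$, which by Markov's inequality happens
with probability at most $2^{-0.07m}$.

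The probability of winning is therefore at most
\[
 4\cdot2^{-m/400}+\mathrm e^{-m/3}+2^{-0.07m}\le6\cdot2^{-m/400}.
\]
This completes the proof of Lemma~\ref{lem:game}. \qed

\section{Upper Bounds for the Partial-Sums Problem}\label{sec:upper}

We prove Theorem~\ref{thm:upper} using buffer trees \cite{Arg03} and the
layering of \cite{CP10}. By storing $A$ explicitly, we turn each assignment
into an addition of a signed $(\delta+1)$-bit value, at a cost of $O(1)$
probes. Arithmetic is modulo $2^b$.

Let $w=\lfloor\frac12\lg\rho\rfloor$ and $f=2^w$. Consider the $f$-ary trie
on the indices $0,\dots,n+1$, whose height is $H=O(L)$. Cut it into layers of
height at most $h=\min\{H,\lceil\sqrt{b/w}\,\rceil\}$, using
$\lceil H/h\rceil$ layers. Each internal node has a buffer of $f$ cells and
one counter per child. This takes $O(n)$ cells, which as usual we assume are
addressable.

An update creates one \emph{record} per layer. The record holds the added
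value and the digits of the index within that layer, so it has
$O(hw+\delta)$ bits. It is delivered to the node at which the index's path
enters the layer.

To deliver a batch of records to a node, append them to its buffer if they
fit. Otherwise \emph{flush} the node. Empty its buffer, group the old and new
records by child, and add each group's total to that child's counter. Then
deliver each group to its child, or discard the groups if the node is at the
bottom of its layer.

A flush of $V\ge fb$ bits costs $O(f+V/b)=O(V/b)$ probes, including any
appends at the children. Each record takes part in at most $h$ flushes. So
the amortized update time is
\[
 O\Bigl(\frac Hh+\frac{H(hw+\delta)}b\Bigr)
 =O\Bigl(1+\frac{\delta L}b+\sqrt{\frac{L\lg n}b}\Bigr).
\]

For $\func{sum}(i)$, follow the path to $i+1$. At each node, add the counters
of the children to the left of the path. Also add the value of each buffered
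record whose digits are lexicographically smaller than those of $i+1$ in that
layer. An update to $i+1$ is never counted. An update to $j\ne i+1$ can
contribute only in the layer where the two paths separate. There its record
is either in a buffer on the query path or has been flushed off the path. In
both cases it is counted once if $j\le i$, and otherwise not at all. The query
uses $O(fH)=O(\sqrt\rho\,L)=o(\rho)$ probes. This proves the theorem.

In external memory with additive updates of $O(\lg n)$ bits, take $h=H$ and
keep the last partial cell of the root's buffer, and that buffer's length, in
the cache. Then $t_u=O(L/B)$ and $t_q=O(\sqrt\rho\,L)$. For $B\ge\lg n$ and
$\rho\ge B^2$, this matches Theorem~\ref{thm:ext}.

\section{Reduction to Select}\label{sec:select}

For an array of positive integers, $\func{select}(v)$ returns the least $i$
with $\func{sum}(i)\ge v$.

\begin{corollary}
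Theorem~\ref{thm:main} holds with \func{select} in place of \func{sum}, for
an array that starts with all entries $1$ and whose updates change a $1$ to
a $2$.
\end{corollary}

\begin{proof}
We use the stretching reduction of \cite[\S7.2]{PD06}. Let $A$ be an array of
$n_0=\lfloor\sqrt n\rfloor-1$ bits. Represent $A[i]$ by a segment of $n_0+1$
entries, the first equal to $1+A[i]$ and the rest equal to $1$. Let
$y=A[1]+\dots+A[i]\le n_0$. The prefix sum at any position $j$ of segment $i$
is $j+y$. Hence $\func{select}(i(n_0+1))=i(n_0+1)-y$, so one query recovers
$y$. Apply Theorem~\ref{thm:main} to $A$; if $\rho>n_0$, the claimed bound is
trivial.
\end{proof}

\section{Open Problems}\label{sec:open}

The most immediate question is the factor $\sqrt{\lg L}$ in
Corollary~\ref{cor:all}. For bits, logarithmic cells and query time
$\lg^2n$, the update time lies between $\Omega(\sqrt{\lg n}/\lg\lg n)$ and
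$O(\sqrt{\lg n/\lg\lg n})$. The loss comes from the advice, which spends
$O(\lg L)$ bits to identify each incoming or outgoing probe. We do not know
whether a data structure can gain as much from adaptivity.

Our lower bound applies to query times below $\lg^2n$, but does not improve
as they decrease. The exact update time at query time $O(\lg n/\lg\lg n)$
remains open. Our results also leave the bounds for dynamic connectivity
unchanged.

Finally, Bob decodes by subtracting the updates that he knows. Predecessor
and range-minimum queries permit no such subtraction. It would be interesting
to know whether buffer trees are optimal for them in the cell-probe model.

\begin{thebibliography}{GLMWZ16}\small

\bibitem[AHR98]{AHR98} S.~Alstrup, T.~Husfeldt and T.~Rauhe. Marked ancestor
problems. \emph{FOCS}, 1998.

\bibitem[Arg03]{Arg03} L.~Arge. The buffer tree: a technique for designing
batched external data structures. \emph{Algorithmica} 37, 2003.

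\bibitem[AWY18]{AWY18} J.~Alman, J.~R.~Wang and H.~Yu. Cell-probe lower bounds
from online communication complexity. \emph{STOC}, 2018.

\bibitem[BF03]{BF03} G.~S.~Brodal and R.~Fagerberg. Lower bounds for external
memory dictionaries. \emph{SODA}, 2003.

\bibitem[CDGS18]{CDGS18} S.~Coretti, Y.~Dodis, S.~Guo and J.~Steinberger.
Random oracles and non-uniformity. \emph{EUROCRYPT}, 2018.

\bibitem[CP10]{CP10} T.~M.~Chan and M.~\Pat. Counting inversions, offline
orthogonal range counting, and related problems. \emph{SODA}, 2010.

\bibitem[Die89]{Die89} P.~F.~Dietz. Optimal algorithms for list indexing and
subset rank. \emph{WADS}, 1989.

\bibitem[FS89]{FS89} M.~L.~Fredman and M.~E.~Saks. The cell probe complexity
of dynamic data structures. \emph{STOC}, 1989.

\bibitem[GLMWZ16]{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and
D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.} 45,
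2016.

\bibitem[GPW17]{GPW17} M.~G\"o\"os, T.~Pitassi and T.~Watson.
Query-to-communication lifting for BPP. \emph{FOCS}, 2017.

\bibitem[IP12]{IP12} J.~Iacono and M.~\Pat. Using hashing to solve the
dictionary problem (in external memory). \emph{SODA}, 2012. arXiv:1104.2799.

\bibitem[Ko26a]{Ko26a} Y.~K.~Ko. An $\Omega((\log n/\log\log n)^2)$ cell-probe
lower bound for dynamic Boolean data structures. arXiv:2603.25914, 2026.

\bibitem[Ko26b]{Ko26b} Y.~K.~Ko. Amortized cell-probe lower bounds for dynamic
Boolean problems. arXiv:2611.11508, 2026.

\bibitem[KSW07]{KSW07} H.~Klauck, R.~\v{S}palek and R.~de~Wolf. Quantum and
classical strong direct product theorems and optimal time-space tradeoffs.
\emph{SIAM J. Comput.} 36, 2007.

\bibitem[Lar12]{Lar12} K.~G.~Larsen. The cell probe complexity of dynamic
range counting. \emph{STOC}, 2012.

\bibitem[MNSW98]{MNSW98} P.~B.~Miltersen, N.~Nisan, S.~Safra and A.~Wigderson.
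On data structures and asymmetric communication complexity. \emph{J. Comput.
Syst. Sci.} 57, 1998.

\bibitem[PD06]{PD06} M.~\Pat{} and E.~D.~Demaine. Logarithmic lower bounds in
the cell-probe model. \emph{SIAM J. Comput.} 35(4):932--963, 2006. Section
numbers refer to arXiv:cs/0502041.

\bibitem[PT06]{PT06} M.~\Pat{} and M.~Thorup. Higher lower bounds for
near-neighbor and further rich problems. \emph{FOCS}, 2006.

\bibitem[PT07]{PT07} M.~\Pat{} and C.~E.~Tarni\c{t}\u{a}. On dynamic bit-probe
complexity. \emph{Theoret. Comput. Sci.} 380, 2007.

\bibitem[PT11]{PT11} M.~\Pat{} and M.~Thorup. Don't rush into a union: take
time to find your roots. \emph{STOC}, 2011. arXiv:1102.1783.

\bibitem[VZ10]{VZ10} E.~Verbin and Q.~Zhang. The limits of buffering: a tight
lower bound for dynamic membership in the external memory model. \emph{STOC},
2010.

\bibitem[WLC26]{WLC26} S.~Wang, Z.~Lu and J.~Chen. The price of order in the
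logarithmic method. arXiv:2608.06388, 2026.

\bibitem[Yi12]{Yi12} K.~Yi. Dynamic indexability and the optimality of
B-trees. \emph{J. ACM} 59, 2012.

\bibitem[Yu16]{Yu16} H.~Yu. Cell-probe lower bounds for dynamic problems via a
new communication model. \emph{STOC}, 2016.

\end{thebibliography}
\end{document}
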